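\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Kl}{\operatorname{Kl}_3}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mat}[1]{\begin{pmatrix}#1\end{pmatrix}}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title[Cancellation in sums of hyper-Kloosterman sums]{Cancellation in sums of hyper-Kloosterman sums, and the $SL(3)$ Kuznetsov formula on average over the level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sum of the hyper-Kloosterman sums $\Kl(a;c)$ over all moduli $c\le X$ has power-saving cancellation for all but $O(X^{5/7+\epsilon})$ of the integers $|a|\le X$, a range in which the large sieve gives nothing. The main tool is an identity: summed over the level, the long-element term of the $SL(3)$ Kuznetsov formula becomes a sum of squares of sums of hyper-Kloosterman sums. Using this identity alternately in both directions, we also prove the smooth Linnik conjecture for the long-element sums of $\Gamma_0(q)$, on average over $q\asymp Q$, for comparable moduli up to $Q^{12/5}$, and the density bound $Q^{3-24\sigma/5+\epsilon}$ for exceptional $GL(3)$ Maass forms of conductor at most $Q$. Weil's bound stops at $Q^2$ and $Q^{3-4\sigma+\epsilon}$. The results are unconditional.
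\end{abstract}

\maketitle

\section{Introduction}
By Weil's theorem, the classical Kloosterman sum
\[ S(m,n,c)=\sum_{\substack{x \bmod c\\ (x,c)=1}} e\left(\frac{mx+n\bar x}{c}\right),\qquad e(x)=e^{2\pi i x}, \]
satisfies $S(1,n,c)\ll c^{1/2+\epsilon}$. Linnik \cite{Lin} predicted that these sums cancel against one another as the modulus varies, and Kuznetsov \cite{Kuz} confirmed this by expanding the sum over $c$ in the spectrum of $SL(2,\Z)$. Deshouillers and Iwaniec \cite{DI} carried the method over to congruence subgroups, and found that an average over the level can make up for our ignorance of the exceptional eigenvalues.

On $SL(3,\Z)$ there are two new kinds of Kloosterman sum, both written down by Bump, Friedberg and Goldfeld \cite{BFG}. The first belongs to the long Weyl element $w_l$. Buttcane \cite{Bu1} proved that smooth sums of these over the two moduli cancel, and later obtained their complete spectral expansion \cite{Bu2}. The second kind belongs to the elements $w_4$ and $w_5$ of order three. For the characters $(a,1)$ and $(1,1)$, the $w_4$ sum is supported on the moduli $(c^2,c)$, where up to the sign of $a$ it is $c^2$ times the hyper-Kloosterman sum
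\[ \Kl(a;c)=\frac1c\sum_{\substack{x,y\bmod c\\ (xy,c)=1}} e\left(\frac{x+y+a\,\overline{xy}}{c}\right). \]
Deligne's theorem and Larsen's appendix to \cite{BFG} give
\begin{equation}\label{eq:Deligne}
\Kl(a;c)\ll c^\epsilon
\end{equation}
uniformly in $a$. The introduction of \cite{Bu1} raises the question of whether these sums also cancel, and points out that \cite[Conjecture 1.2]{BFG} suggests they do not. A weak analogue of Linnik's prediction would be the following.

\begin{conj}\label{conj}
For each integer $a\ne0$ there is a $\delta>0$ such that
\[ \sum_{c\le X}\Kl(a;c)\ll X^{1-\delta}. \]
\end{conj}

A spectral expansion of such sums was found in \cite{Bu3}, but estimating it term by term gives a bound which is worse than \eqref{eq:Deligne} by a factor $X^{1/2}$. On average over $a$, the classical large sieve gives
\begin{equation}\label{eq:classical}
\sum_{|a|\le A}\Bigl|\sum_{c\le X}\Kl(a;c)\Bigr|^2\ll X(A+X^2).
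\end{equation}
This improves on \eqref{eq:Deligne} only when $A$ is larger than $X$, so that $a$ runs through every residue class to every modulus. One can do better with moduli that factor conveniently, as in the work of Luo \cite{Luo}, but a power saving in the full sum must also account for the prime moduli. To our knowledge, no such saving was known for $A\le X$. Our main result provides one.

\begin{thm}\label{thm:main}
For every $\epsilon>0$ there is a $k$ such that, for all $A,X\ge1$ and all smooth $f$ supported in $[\frac12,2]$,
\[ \sum_{|a|\le A}\Bigl|\sum_{c}\Kl(a;c)f\Bigl(\frac cX\Bigr)\Bigr|^2\ll_\epsilon\|f\|_{C^k}^2\,X^{1+\epsilon}\bigl(A+X^{12/7}\bigr). \]
\end{thm}

\begin{cor}\label{cor:main}
For every $\epsilon>0$ there is a $\delta>0$ such that
\[ \Bigl|\sum_{c\le X}\Kl(a;c)\Bigr|\le X^{1-\delta} \]
for all but $O\bigl(X^\epsilon(X^{5/7}+A/X)\bigr)$ of the integers $|a|\le A$.
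\end{cor}

So there is a power saving for almost all $|a|\le X^{5/7+\epsilon}$, and square-root cancellation in mean square as soon as $A\ge X^{12/7}$. We do not prove Conjecture~\ref{conj} for any prescribed $a\neq0$.

The proof runs through the long-element sums of higher level, and it gives new information about them as well. Let $\Gamma_0(q)\subset SL(3,\Z)$ consist of the matrices with bottom row congruent to $(0,0,*)$ modulo $q$. Let $S_q(D)$ be its long-element Kloosterman sum with both characters equal to $(1,1)$ and with signed moduli $D=(D_1,D_2)$; the definition is \eqref{eq:Sdef} below. For $\varphi\in C_c^\infty((\R^\times)^2)$, put
\[ L_q(\varphi,C)=\sum_{D_1,D_2\ne0}\frac{S_q(D)}{|D_1D_2|}\,\varphi\Bigl(\frac{D_1}{C},\frac{D_2}{C}\Bigr). \]
The smooth form of Linnik's conjecture is that $L_q(\varphi,C)\ll C^\epsilon$.

\begin{thm}\label{thm:long}
Let $C\ge Q\ge1$ and $W\in C_c^\infty(\R^+)$. Then
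\begin{align}
\sum_{Q\le q<2Q}|L_q(\varphi,C)|&\ll_{\varphi,\epsilon} C^\epsilon\Bigl(Q+\Bigl(\frac CQ\Bigr)^{5/7}\Bigr),\label{eq:long1}\\
\sum_{q}W\Bigl(\frac qQ\Bigr)L_q(\varphi,C)&\ll_{\varphi,W,\epsilon} C^\epsilon\Bigl(\frac{C}{Q^2}+\Bigl(\frac CQ\Bigr)^{5/7}\Bigr).\label{eq:long2}
\end{align}
\end{thm}

At $Q=1$ this is the bound of \cite{Bu1} for comparable moduli. Weil's bound gives $C^{1+\epsilon}/Q$ for both sums, which proves the conjecture for $C\le Q^2$, and \eqref{eq:long1} extends this range on average to $C\le Q^{12/5}$. Inside that range, \eqref{eq:long2} is stronger than what the conjecture gives when applied to one level at a time.

The extra range has a spectral consequence. Fix a compact set $\Omega$ of Langlands parameters. Let $N(\sigma,Q)$ count the cuspidal representations of $PGL(3)$ over $\Q$ which have conductor at most $Q$, are spherical at infinity, and have parameter $\mu\in\Omega$ with $\max_j|\operatorname{Re}\mu_j|\ge\sigma$.

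\begin{thm}\label{thm:density}
For $\sigma>0$ we have $N(\sigma,Q)\ll_{\Omega,\sigma,\epsilon}Q^{3-\frac{24}{5}\sigma+\epsilon}$.
\end{thm}

Sarnak's density hypothesis corresponds to the exponent $3-2\sigma$. Blomer, Buttcane and Maga \cite[Theorem 4]{BBM} proved the bound $q^{2-4\sigma+\epsilon}$ at a single prime level, which corresponds to $3-4\sigma$, and Blomer \cite{Bl} extended it to $GL(n)$. Those proofs estimate the Kloosterman sums in absolute value. By a different method, Lichtman and Pascadi \cite{LP} obtained the exponent $3(1-2\sigma)/(2\sigma)$. Theorem~\ref{thm:density} improves on both for $0<\sigma<(5-\sqrt5)/8=0.345\ldots$, and there is nothing to count beyond $\frac5{14}=0.357\ldots$.

The exponent $\frac57$ is $2\theta$, where $\theta=\frac5{14}$ is the Kim--Sarnak bound. The proofs work for any admissible $\theta\ge\frac3{10}$, with $\frac57$ replaced by $2\theta$ and $\frac{12}5$ by $1+\frac1{2\theta}$. Under the Ramanujan--Selberg conjecture they give $X^{3/2}$ in place of $X^{12/7}$ in Theorem~\ref{thm:main}. We make no use of the recent work on the adjoint lift begun by Gan \cite{Gan}.

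The link between the two kinds of sum is easy to see when $q$, $c_1$ and $c_2$ are coprime in pairs:
\[ \sum_{a\bmod c_1c_2}\Kl(a;c_1)\overline{\Kl(a;c_2)}\,e\Bigl(\frac{aq}{c_1c_2}\Bigr)=\frac1q\,S_q(qc_1,qc_2). \]
Thus the level $q$ is the Fourier dual of the index $a$. A long average over the level is a short sum of squares, and we may lengthen a sum of squares. This trades large levels for smaller ones, where the spectral gap is more effective. The result is a better density theorem, which improves the estimate at the smaller levels, and so on.

Several ingredients have earlier sources. The recursion is modelled on the one used by Deshouillers and Iwaniec \cite{DI}, although their way of changing the level is different. Lengthening a sum of squares before Poisson summation is familiar from Heath-Brown's quadratic large sieve \cite{HB}. Our identity starts from the formula of K{\i}ral and Nakasuji \cite{KN} for the long-element sum; see also \cite{BBu}, and \cite{BL}, where that formula is combined with Voronoi summation. Test functions supported on the big cell are due to Cogdell and Piatetski-Shapiro \cite{CPS}, and were used on $SL(3)$ in \cite{Bu2}.

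\section{Background}\label{sec:background}
We write $\|\cdot\|_k$ for the $C^k$ norm, so that $\|\cdot\|_0$ is the supremum. Test functions are supported in an arbitrary but fixed compact subset of their domain. Implied constants may depend on this set and on $\epsilon$. The letter $k$, when it counts derivatives, denotes an integer which is large enough in terms of $\epsilon$ and may change from line to line.

Let $G=SL(3,\R)$, let $U$ be the upper triangular unipotent subgroup, and let $\psi(u)=e(u_{12}+u_{23})$. Set
\[ \Delta_1(g)=g_{31},\qquad\Delta_2(g)=g_{22}g_{31}-g_{21}g_{32},\qquad w(t)=\mat{&&-1/t_2\\&t_2/t_1&\\t_1&&}. \]
The big cell is the set where $\Delta_1\Delta_2\ne0$. Each of its elements is uniquely of the form $g=u\,w(t)\,u'$ with $u,u'\in U$. Here $t=\Delta(g)$ and
\begin{equation}\label{eq:bruhat}
\begin{aligned}
u_{12}&=\frac{g_{12}g_{31}-g_{11}g_{32}}{t_2},&\qquad u_{23}&=\frac{g_{21}}{t_1},\\
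u'_{23}&=\frac{g_{23}g_{31}-g_{21}g_{33}}{t_2},& u'_{12}&=\frac{g_{32}}{t_1}.
\end{aligned}
\end{equation}
We put $\Psi(g)=\psi(u)\psi(u')$ and
\begin{equation}\label{eq:Sdef}
S_q(D)=\sum_{\substack{\gamma\in U(\Z)\backslash\Gamma_0(q)/U(\Z)\\ \Delta(\gamma)=D}}\Psi(\gamma).
\end{equation}

For $C\ge1$, put $y=C^{-1/2}$ and $b_y=\operatorname{diag}(y,1,y^{-1})$. To a continuous, compactly supported $\Phi$ on $G$ we attach the Poincar\'e series
\[ P_q(\Phi,C)(g)=C\int_{U(\Z)\backslash U}\ \sum_{\gamma\in\Gamma_0(q)}\Phi(b_y^{-1}u^{-1}\gamma g)\,\psi(u)\,du. \]
It lies in $L^2(\Gamma_0(q)\backslash G)$, where the Haar measure does not depend on $q$. Let $R$ be the right regular representation, and for continuous $v$ let
\[ \ell_y(v)=y^{-2}\int_{U(\Z)\backslash U}v(ub_y)\psi(u)\,du. \]
Then $\ell_y(R(\Phi)v)=\int v\,P_q(\Phi,C)$, so $\|P_q(\Phi,C)\|$ is the norm of the functional $\ell_yR(\Phi)$. With $\Phi^*(g)=\overline{\Phi(g^{-1})}$, unfolding gives
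\begin{equation}\label{eq:inner}
\langle P_q(\Phi_1,C),P_q(\Phi_2,C)\rangle=I_q(\Phi_1*\Phi_2^*,C),
\end{equation}
where
\[ I_q(F,C)=C^2\iint_{(U(\Z)\backslash U)^2}\ \sum_{\gamma\in\Gamma_0(q)}F(b_y^{-1}u^{-1}\gamma u'b_y)\,\psi(u)\overline{\psi(u')}\,du\,du'. \]
This is the only form of the Kuznetsov formula that we need.

We will write test functions as convolutions by means of a parametrix \cite[Lemma 4.1]{Ar}. For each $k$ there are $\zeta_1,\zeta_2\in C_c^k(G)$ and an invariant differential operator $\mathcal D$ such that every $F\in C_c^\infty(G)$ satisfies
\begin{equation}\label{eq:parametrix}
F=(\mathcal DF)*\zeta_1+F*\zeta_2 .
\end{equation}

The spectrum enters through two known results. First, let $\pi$ be an isobaric sum of unitary cuspidal representations over $\Q$, of total degree three. Then $\pi_\infty$ is either tempered or a principal series with $\operatorname{Re}\mu=(\sigma,0,-\sigma)$, where
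\[ 0<\sigma\le\theta=\tfrac5{14}. \]
This bound is due to Kim and Sarnak \cite{KS}, and to Blomer and Brumley \cite[Theorem 1]{BB} in the ramified case. Second, let $p_0\ge2$. If a unitary representation of $G$ has a dense subspace of vectors whose matrix coefficients lie in $L^p(G)$ for every $p>p_0$, then all of its matrix coefficients do \cite[Theorem 5.3]{SW}.

Let $\cH_q^0$ be the common kernel in $L^2(\Gamma_0(q)\backslash G)$ of all the functionals $\ell_yR(\Phi)$, and let $\cH_q$ be its orthogonal complement. Both are closed and $G$-invariant.

\begin{lem}\label{lem:gap}
For $\Phi_1,\Phi_2\in C_c(G)$ and $0<t\le1$, the operator $R(\Phi_1)R(b_t)R(\Phi_2)$ has norm $\ll t^{2-2\theta-\epsilon}\|\Phi_1\|_0\|\Phi_2\|_0$ on $\cH_q$, uniformly in $q$.
\end{lem}
\begin{proof}
In Langlands' spectral decomposition, the terms that are not induced from cuspidal data are the constants and the Eisenstein series induced from characters of a maximal Levi subgroup \cite{MW}. These have no non-degenerate Fourier coefficients, so they lie in $\cH_q^0$. Hence $\cH_q$ is contained in a direct integral of representations $\pi_\infty$ as above.

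Let $p>2/(1-\theta)$. The $SO(3)$-finite coefficients of such a $\pi_\infty$ are bounded by a multiple of the spherical function with parameter $(\theta,0,-\theta)$, so they lie in $L^p(G)$. Therefore all coefficients of any countable direct sum of these representations lie in $L^p(G)$. By the closed graph theorem,
\[ \|\langle\pi_\infty(\cdot)v,v'\rangle\|_{L^p}\ll_p\|v\|\,\|v'\|. \]
The constant is independent of $\pi_\infty$, since a sequence of counterexamples would give a direct sum for which the bound fails. By H\"older's inequality, $R(\Theta)$ has norm $\ll\|\Theta\|_{L^1}^{1-1/p}\|\Theta\|_0^{1/p}$ on $\cH_q$ for every $\Theta\in C_c(G)$.

Take $\Theta=\Phi_1*\delta_{b_t}*\Phi_2$ with $\|\Phi_i\|_0=1$. Then $\|\Theta\|_{L^1}\ll1$. Moreover, $\|\Theta\|_0$ is at most the measure of a set of $g$ on which both $g$ and $b_t^{-1}gb_t$ are bounded. On that set $g_{12},g_{23}\ll t$ and $g_{13}\ll t^2$, so $\|\Theta\|_0\ll t^4$. Now let $p$ approach $2/(1-\theta)$.
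\end{proof}

\section{Methods}\label{sec:methods}
We first describe the squares. For a column vector $\xi=(x,c)^T\in\Z^2$ with $c\ne0$, put $K(\xi)=S(1,x,|c|)$. This is real, and it is invariant under the group $N$ of matrices $n(j)=\smat{1&j\\0&1}$, $j\in\Z$.

For $r\ge1$, let $\Gamma_0^{(2)}(r)\subset SL(2,\Z)$ be the usual congruence subgroup, and let $\fo$ run over its orbits on $\Z^2\setminus\{0\}$. Fix $B_\fo\in SL(2,\R)$ with first column in $\fo$. The stabilizer of that column in $\Gamma_0^{(2)}(r)$ is $B_\fo n(\omega_\fo\Z)B_\fo^{-1}$ for some $\omega_\fo>0$. For $\xi=(x,c)^T\in\fo$ with $c\ne0$, choose $\gamma\in\Gamma_0^{(2)}(r)$ with
\[ \gamma B_\fo=\mat{x&*\\c&c\,z(\xi)}. \]
This defines $z(\xi)$ modulo $\omega_\fo$, and $z$ is $N$-invariant. For $f\in C_c^\infty(\R^\times)$ and $\nu\in\omega_\fo^{-1}\Z$, we form the finite sum
\[ E_{r,\fo}(\nu;f)=\sum_{\substack{\xi=(x,c)^T\in N\backslash\fo\\ c\ne0}}K(\xi)\,e(\nu z(\xi))\,\frac{f(rc)}{c^2}. \]
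For a given $f$, it vanishes for all but finitely many pairs $(r,\fo)$.

When $r=1$ and $\fo$ is the set of primitive vectors, we take $B_\fo=I$. Then $\omega_\fo=1$ and $z(\xi)=\bar x/c$, so for $f$ supported in $\R^+$ and $a\in\Z$,
\begin{equation}\label{eq:EisKl}
E_{1,\fo}(a;f)=\sum_{c\ge1}\Kl(a;c)\frac{f(c)}{c}.
\end{equation}
The other pairs $(r,\fo)$ are there to make the next identity exact. We will never have to estimate them separately.

For a Schwartz function $V$, with $\hat V(t)=\int V(\nu)e(-\nu t)\,d\nu$, set
\[ \cQ(f_1,f_2;V)=\sum_{r\ge1}\sum_\fo\frac1{\omega_\fo}\sum_{\nu\in\omega_\fo^{-1}\Z}V(r^3\nu)\,E_{r,\fo}(\nu;f_1)\overline{E_{r,\fo}(\nu;f_2)}. \]
In section \ref{sec:level} we prove:

\begin{thm}\label{thm:identity}
For $f_1,f_2\in C_c^\infty(\R^\times)$,
\[ \cQ(f_1,f_2;V)=\cQ_0+\sum_{q\in\Z\setminus\{0\}}\sum_{D}\frac{S_{|q|}(D)}{|D_1D_2|}\cdot\frac{|q|^3}{|D_1D_2|}\,f_1\Bigl(\frac{D_1}q\Bigr)\overline{f_2\Bigl(\frac{D_2}q\Bigr)}\,\hat V\Bigl(\frac{q^3}{D_1D_2}\Bigr), \]
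where
\[ |\cQ_0|\le|\hat V(0)|\sum_{r\ge1}\sum_{c\ne0}\sum_\pm\frac{|f_1(rc)f_2(\pm rc)|}{r^3c^2}. \]
\end{thm}

We also need the geometric expansion of \eqref{eq:inner}. With $y=C^{-1/2}$, define
\[ \cO_F(t)=|t_1t_2|\iint_{U\times U}F(u\,w(t)\,u')\,e\bigl(-y(u_{12}+u_{23}+u_{12}'+u_{23}')\bigr)\,du\,du'. \]

\begin{prop}\label{prop:geometric}
Let $F\in C_c(G)$ and $C\ge1$.
\begin{enumerate}
\item Uniformly in $q$,
\[ I_q(F,C)=\sum_D\frac{S_q(D)}{|D_1D_2|}\,\cO_F\Bigl(\frac DC\Bigr)+O(\|F\|_0\,C^\epsilon). \]
The error term is zero if $F$ is supported in the big cell.
\item The function $\cO_F$ is supported where $t_1,t_2\ll1$, and
\[ \cO_F(t)\ll\|F\|_0\log(2+|t_1t_2|^{-1}). \]
\item If $F\in C_c^{i+j}(G)$ and $|t_1|,|t_2|\gg y$, then
\[ (t_1\partial_{t_1})^i(t_2\partial_{t_2})^j\cO_F(t)\ll_{i,j}\|F\|_{i+j}\log(2+|t_1t_2|^{-1}). \]
\end{enumerate}
\end{prop}
The first part is proved in section \ref{sec:poincare}, and the other two in section \ref{sec:bounds}.

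The argument moves between two statements. Write $f_X=f(\cdot/X)$, and let
\[ \cM(f;A)=\sum_{r\ge1}\sum_\fo\frac1{\omega_\fo}\sum_{\substack{\nu\in\omega_\fo^{-1}\Z\\ r^3|\nu|\le A}}|E_{r,\fo}(\nu;f)|^2, \]
which is non-decreasing in $A$. We say that $(M_\beta)$ holds if, for every $\epsilon>0$,
\begin{equation}\tag{$M_\beta$}
\cM(f_X;A)\ll\|f\|_k^2\,X^\epsilon\Bigl(\frac AX+X^\beta\Bigr)\qquad(X\ge1,\ A>0).
\end{equation}
We say that $(P_\alpha)$ holds if, for every $\epsilon>0$ and all $\Phi\in C_c^k(G)$,
\begin{equation}\tag{$P_\alpha$}
\sum_{Q\le q<2Q}\|P_q(\Phi,C)\|^2\ll\|\Phi\|_k^2\,Q^{1+\epsilon}\qquad(1\le C\le Q^{1+\alpha}).
\end{equation}
The spectral gap extends the second statement to all $C$. This is shown in section \ref{sec:poincare}.

\begin{prop}\label{prop:extend}
If $(P_\alpha)$ holds, then for all $C,Q\ge1$,
\[ \sum_{Q\le q<2Q}\|P_q(\Phi,C)\|^2\ll\|\Phi\|_k^2\,(CQ)^\epsilon\,Q\Bigl(1+\Bigl(\frac{C}{Q^{1+\alpha}}\Bigr)^{2\theta}\Bigr). \]
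\end{prop}

In section \ref{sec:applications} we read Theorem~\ref{thm:identity} first from left to right and then from right to left, with the following outcomes.

\begin{prop}\label{prop:PtoM}
If $1\le\alpha\le2$ and $(P_\alpha)$ holds, then $(M_\beta)$ holds with
\[ \beta=1-\frac{1-2\theta}{2-2\theta\alpha}. \]
\end{prop}

\begin{prop}\label{prop:MtoP}
The statement $(P_1)$ holds. If $\frac35\le\beta\le1$ and $(M_\beta)$ holds, then so does $(P_{1/\beta})$.
\end{prop}

The results of the introduction follow by iterating these two propositions.

\section{Summation over the Level}\label{sec:level}

\subsection{The Long Element Sum}
For $h\in\Z$ and $c_1,c_2\ne0$, put
\[ T(h;c_1,c_2)=\sum_{\xi_1,\xi_2}K(\xi_1)K(\xi_2)\,\#\{M\in SL(2,\Z):M\xi_2=\xi_1,\ M_{21}=h\}, \]
where $\xi_i$ runs modulo $N$ over the integer vectors with lower entry $c_i$. The next lemma is a form of the formula of K{\i}ral and Nakasuji \cite{KN}. We include a proof because we need both the level and the signs.

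\begin{lem}\label{lem:KN}
For $q\in\Z\setminus\{0\}$,
\[ S_{|q|}(D)=\sum_{\substack{r\ge1\\ qr\mid(D_1,D_2)}}|qr|\;T\Bigl(qr;\frac{D_1}{qr},\frac{D_2}{qr}\Bigr). \]
\end{lem}
\begin{proof}
Fix $h\ne0$, of either sign. It suffices to show that the double cosets in $SL(3,\Z)$ with $\gcd(\gamma_{31},\gamma_{32})=|h|$ have $\Delta(\gamma)=(hc_1,hc_2)$ for some integers $c_i$, and that they contribute $|h|\,T(h;c_1,c_2)$.

Let $\iota$ and $\jmath$ embed $SL(2)$ as the upper left and lower right blocks. Let $P\subset SL(3,\Z)$ be the group of matrices with bottom row $(0,0,1)$. Looking at bottom rows, we see that the matrices in question form the disjoint union of the sets $P\jmath(M)P$, where
\[ M=\mat{p&m\\h&s}\in SL(2,\Z) \]
and one such $M$ is chosen for each reduced class $s$ modulo $h$. So every $U(\Z)$-double coset has a representative
\[ \gamma=\iota(\gamma_2)\,\jmath(M)\,\iota(\gamma_1),\qquad\gamma_1=\mat{x&*\\c_1&\bar x},\quad\gamma_2=\mat{\bar v&*\\-c_2&v}, \]
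with $\gamma_1\in SL(2,\Z)/N$ and $\gamma_2\in N\backslash SL(2,\Z)$. Multiplying out gives $\Delta(\gamma)=(hc_1,hc_2)$. When $c_1c_2\ne0$, \eqref{eq:bruhat} gives
\[ \Psi(\gamma)=e\Bigl(\frac{\bar x+x_1x}{c_1}-\frac{\bar v+x_2v}{c_2}\Bigr),\qquad x_1=\frac{sc_1-c_2}{h},\quad x_2=\frac{c_1-pc_2}{h}. \]

The remaining ambiguity in the representative comes from $P\cap\jmath(M)P\jmath(M)^{-1}$. This group consists of the matrices $I+jE_{12}+lE_{13}$ with $j,l\in\Z$, and it acts by
\[ (v,x)\mapsto\bigl(v-jc_2,\ x-(jp+lh)c_1\bigr). \]
We therefore obtain each double coset once by taking $v$ modulo $c_2$ and $x$ modulo $hc_1$, with $(v,c_2)=(x,c_1)=1$.

The sum over $x$ vanishes unless $x_1\in\Z$, and this condition is equivalent to $x_2\in\Z$. When it holds, the sum over $x$ and $v$ equals $|h|K(\xi_1)K(\xi_2)$, where $\xi_i=(x_i,c_i)^T$. These two vectors are the only solution of
\[ \mat{s&m\\h&p}\xi_2=\xi_1 \]
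with lower entries $c_1$ and $c_2$.

On the other hand, $T(h;c_1,c_2)$ is the sum of $K(\xi_1)K(\xi_2)$ over the $N\times N$-orbits of triples $(\xi_1,\xi_2,M')$ with $M'\xi_2=\xi_1$ and $M'_{21}=h$. The group $N\times N$ acts freely on the matrices $M'$, and the matrices $\smat{s&m\\h&p}$ represent the orbits. So the two sums agree.
\end{proof}

The congruence $sc_1\equiv c_2\pmod h$ has at most $(h,c_1,c_2)$ solutions, so Weil's bound gives $T(h;c_1,c_2)\ll(h,c_1,c_2)|c_1c_2|^{1/2+\epsilon}$ for $h\ne0$. Summing over $c_1$, $c_2$ and the multiples $h$ of $q$, we obtain
\begin{equation}\label{eq:Weil}
\sum_{|D_1|\le C_1}\sum_{|D_2|\le C_2}\frac{|S_q(D)|}{|D_1D_2|}\ll(C_1C_2)^{\frac12+\epsilon}\sum_{q\mid h}\frac1{h^2}\ll\frac{(C_1C_2)^{\frac12+\epsilon}}{q^2}.
\end{equation}

\subsection{The Sum of Squares}
We now prove Theorem~\ref{thm:identity}. Open the sums $E_{r,\fo}$ in the definition of $\cQ$. For $\xi_1,\xi_2\in\fo$, with $z_i=z(\xi_i)$, Poisson summation gives
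\[ \frac1{\omega_\fo}\sum_{\nu\in\omega_\fo^{-1}\Z}V(r^3\nu)\,e(\nu(z_1-z_2))=\frac1{r^3}\sum_{j\in\Z}\hat V\Bigl(\frac{z_2-z_1-j\omega_\fo}{r^3}\Bigr). \]
Let $B_i\in\Gamma_0^{(2)}(r)B_\fo$ have first column $\xi_i$ and bottom row $(c_i,c_iz_i)$. The elements of $\Gamma_0^{(2)}(r)$ which take $\xi_2$ to $\xi_1$ are exactly the matrices $M=B_1n(j\omega_\fo)B_2^{-1}$, $j\in\Z$, and
\[ M_{21}=c_1c_2(z_2-z_1-j\omega_\fo). \]
There are no such elements if $\xi_1$ and $\xi_2$ lie in different orbits. Writing $M_{21}=qr$ and summing over $\fo$, we find
\[ \cQ(f_1,f_2;V)=\sum_{r\ge1}\sum_{c_1,c_2\ne0}\frac{f_1(rc_1)\overline{f_2(rc_2)}}{r^3c_1^2c_2^2}\sum_{q\in\Z}T(qr;c_1,c_2)\,\hat V\Bigl(\frac{q}{r^2c_1c_2}\Bigr). \]

For $q\ne0$, put $D_i=qrc_i$. Then
\[ rc_i=\frac{D_i}q,\qquad\frac q{r^2c_1c_2}=\frac{q^3}{D_1D_2},\qquad\frac1{r^3c_1^2c_2^2}=|qr|\,\frac{|q|^3}{(D_1D_2)^2}, \]
and Lemma~\ref{lem:KN} evaluates the sum over $r$.

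Let $\cQ_0$ be the contribution of $q=0$. Here $M\in\pm N$, so $c_2=\pm c_1$, and
\[ |T(0;c,\pm c)|=\Bigl|\sum_{x\bmod c}S(1,x,|c|)\,S(1,\pm x,|c|)\Bigr|\le c^2 \]
by Cauchy's inequality and Parseval's identity. This completes the proof.\qed

\section{The Poincar\'e Series}\label{sec:poincare}

\subsection{The Weyl Element Terms}
We prove the first part of Proposition~\ref{prop:geometric} by sorting $\gamma$ into Bruhat cells. We will use the fact that
\begin{equation}\label{eq:coset}
\int_U|F(ug)|\,du\ll\|F\|_0
\end{equation}
uniformly in $g\in G$. This integral vanishes unless the Pl\"ucker coordinates of $g$, that is, its bottom row and the $2\times2$ minors of its last two rows, are bounded.

\subsubsection{Long Element Term}
The group $U(\Z)\times U(\Z)$ acts freely on the big cell, so this cell contributes
\[ C^2\sum_DS_q(D)\iint_{U\times U}F(b_y^{-1}u\,w(D)\,u'b_y)\,\overline{\psi(u)\psi(u')}\,du\,du'. \]
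Conjugating $u$ and $u'$ by $b_y$ gives a Jacobian $y^8=C^{-4}$, and $b_y^{-1}w(D)b_y=w(D/C)$. This is the stated main term. If $F$ is supported in the big cell, nothing else contributes.

\subsubsection{The Remaining Terms}
The Kloosterman sums of $\Gamma_0(q)$ for the other cells are computed in \cite[Theorem 6 and its proof]{BBM}. The two simple reflections fail the compatibility condition and contribute nothing. The identity cell contributes $O(\|F\|_0)$ by \eqref{eq:coset}. For $w_4$ and $w_5$, the only moduli that occur are, up to sign and order, $(c^2,c)$ with $q\mid c$, and the sum is then $c^2\Kl(\pm1;c)$.

A $w_4$ term is $C^2$ times this sum, times an integral over $u\in U$ and over those $u'\in U$ with $u'_{23}=0$. Conjugation by $b_y$ now has Jacobian $y^7$. By \eqref{eq:Deligne}, the term is
\[ \ll c^{2+\epsilon}y^3\iint|F(u\,\dot w\,u')|\,du\,du', \]
where $\dot w$ is a monomial matrix for $w_4$ with $|\dot w_{31}|=y^2c^2$ and $|\dot w_{23}\dot w_{31}|=yc$. The Pl\"ucker coordinates of $\dot wu'$ include $\pm yc$, $\pm y^2c^2u'_{13}$ and $\pm ycu'_{12}$. So by \eqref{eq:coset} the integral vanishes unless $c\ll C^{1/2}$, and it is $\ll\|F\|_0(yc)^{-3}$. The sum over $c$ is $O(\|F\|_0C^\epsilon)$.

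The substitution $\gamma\mapsto\gamma^{-1}$ exchanges the $w_4$ and $w_5$ cells, so the $w_5$ terms satisfy the same bound.\qed

\subsection{Increasing the Size of the Moduli}
We prove Proposition~\ref{prop:extend} by a version of Margulis' thickening argument. We may assume that $C>Q^{1+\alpha}$. Let $\kappa>0$ be small, and put
\[ \lambda=C^{-\kappa},\qquad C_0=\min(Q^{1+\alpha},C^{1-2\kappa}),\qquad y_0=C_0^{-1/2},\qquad t=\frac y{y_0}\le\lambda. \]

Let $B^-$ be the group of lower triangular matrices in $G$ with positive diagonal. We use exponential coordinates on $B^-$: two on the diagonal, and three in the positions $(2,1)$, $(3,2)$ and $(3,1)$. Choose $\chi\in C_c^\infty(\R)$ with $\int\chi=1$ and with vanishing moments of orders $1,\dots,J$. Let $m$ be the product measure on $B^-$ with density $\lambda^{-1}\chi(\cdot/\lambda)$ in each diagonal coordinate and density $\chi$ in each of the others.

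The image $m'$ of $m$ under $g\mapsto b_t^{-1}gb_t$ is a product of dilates of $\chi$, of widths $\lambda,\lambda,t,t,t^2$. None of these exceeds $\lambda$, so Taylor's theorem gives
\begin{equation}\label{eq:taylor}
\|\Phi-m'*\Phi\|_0\ll_J\lambda^{J+1}\|\Phi\|_{J+1}.
\end{equation}

Fix $\eta\in C_c^\infty(U)$ with integral one. The product map $U\times B^-\to G$ is an open embedding. It carries the measure $\eta(u)\psi(b_{y_0}ub_{y_0}^{-1})\,du\times m$ to a measure with a smooth density $\Phi_0$, and $\|\Phi_0\|_j\ll_j\lambda^{-2-j}$. From the relations
\[ \ell_{y_0}R(u)=\overline{\psi(b_{y_0}ub_{y_0}^{-1})}\,\ell_{y_0},\qquad\ell_{y_0}R(b_t)=t^2\ell_y, \]
we get $\ell_{y_0}R(\Phi_0)R(b_t)=\ell_{y_0}R(m)R(b_t)=t^2\ell_yR(m')$. Write $\Phi_0=\Phi_1*\zeta_1+\Phi_2*\zeta_2$ by \eqref{eq:parametrix}, with continuous $\zeta_i$. Then
\[ \ell_yR(\Phi)=t^{-2}\sum_{i=1,2}\ell_{y_0}R(\Phi_i)\cdot R(\zeta_i)R(b_t)R(\Phi)+\ell_yR(\Phi-m'*\Phi). \]

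Each functional here vanishes on $\cH_q^0$, so Lemma~\ref{lem:gap} applies to the first two terms. For the last term, \eqref{eq:inner}, Proposition~\ref{prop:geometric} and \eqref{eq:Weil} give the crude bound $\|P_q(\Phi',C)\|\ll C\|\Phi'\|_0$ for any $\Phi'$. If $J\ge1/\kappa$, then \eqref{eq:taylor} yields
\[ \|P_q(\Phi,C)\|\ll t^{-2\theta-\epsilon}\|\Phi\|_0\sum_{i=1,2}\|P_q(\Phi_i,C_0)\|+\|\Phi\|_{J+1}. \]

The $\Phi_i$ do not depend on $q$, and $C_0\le Q^{1+\alpha}$. Let $k_0$ be the number of derivatives required in $(P_\alpha)$ for the given $\epsilon$. Squaring and summing over $q$, we obtain
\[ \sum_{Q\le q<2Q}\|P_q(\Phi,C)\|^2\ll\|\Phi\|_{J+1}^2\,\lambda^{-O(k_0+1)}\Bigl(\frac C{C_0}\Bigr)^{2\theta+\epsilon}Q^{1+\epsilon}. \]
Finally, $C/C_0\le C^{2\kappa}\cdot C/Q^{1+\alpha}$. The proposition follows on taking $\kappa$ small in terms of $\epsilon$ and $k_0$.\qed

\section{Applications}\label{sec:applications}

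\subsection{From Poincar\'e Series to Hyper-Kloosterman Sums}
Assume $(P_\alpha)$. Given $\varphi\in C_c^\infty((\R^\times)^2)$, let $F$ vanish off the big cell, and set
\[ F(u\,w(t)\,u')=\frac{\varphi(t)}{|t_1t_2|}\,\eta(u)\eta(u')\,e\bigl(y(u_{12}+u_{23}+u'_{12}+u'_{23})\bigr). \]
Then $\|F\|_j\ll_j\|\varphi\|_j$ uniformly in $y\le1$, and $\cO_F=\varphi$. So $I_q(F,C)=L_q(\varphi,C)$. By \eqref{eq:parametrix} and \eqref{eq:inner},
\[ L_q(\varphi,C)=\langle P_q(\mathcal DF,C),P_q(\zeta_1^*,C)\rangle+\langle P_q(F,C),P_q(\zeta_2^*,C)\rangle, \]
where the $\zeta_i$ have as many derivatives as we please. Cauchy's inequality and Proposition~\ref{prop:extend} give
\begin{equation}\label{eq:Lbound}
\sum_{Q\le q<2Q}|L_q(\varphi,C)|\ll\|\varphi\|_k\,(CQ)^\epsilon\,Q\Bigl(1+\Bigl(\frac C{Q^{1+\alpha}}\Bigr)^{2\theta}\Bigr).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:PtoM}]
Since $\cM(f_X;A)$ is non-decreasing in $A$, it is enough to treat $A\ge X^{1+\beta}$. Put $H=X^2/A$, so that $H\le X^{1-\beta}$.

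Choose a non-negative Schwartz function $V_0$ which is at least $1$ on $[-1,1]$ and has compactly supported Fourier transform. Then
\[ \cM(f_X;A)\le\cQ(f_X,f_X;V_0(\cdot/A)), \]
and we apply Theorem~\ref{thm:identity}. The term $\cQ_0$ is $O(\|f\|_0^2A/X)$, and the other terms have $q\ll H$. When $Q\le\pm q<2Q$, the weight attached to $S_{|q|}(D)/|D_1D_2|$ is
\[ \frac QH\cdot\frac{s^3}{|t_1t_2|}\,f\Bigl(\pm\frac{t_1}s\Bigr)\overline{f\Bigl(\pm\frac{t_2}s\Bigr)}\,\hat V_0\Bigl(\pm\frac QH\,\frac{s^3}{t_1t_2}\Bigr),\qquad t=\frac D{QX},\quad s=\frac{|q|}Q. \]
Apart from the first factor $Q/H$, this has $C^j$ norm $O_j(\|f\|_j^2)$ in $(t,s)$. We multiply by a smooth cutoff in $s$, expand in a Fourier series in $s$, and apply \eqref{eq:Lbound} with $C=QX$ to each coefficient. Summing over the powers of two $Q\ll H$ gives
\begin{align*}
\cM(f_X;A)&\ll\|f\|_k^2X^\epsilon\Bigl(\frac XH+\sum_{Q\ll H}\frac{Q^2}H\Bigl(1+\Bigl(\frac X{Q^\alpha}\Bigr)^{2\theta}\Bigr)\Bigr)\\
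&\ll\|f\|_k^2X^\epsilon\,\frac{X+H^2+X^{2\theta}H^{2-2\theta\alpha}}{H}.
\end{align*}
Now $X^{2\theta}H^{2-2\theta\alpha}\le X$ by the definition of $\beta$. Also $H^2\le X$, because $\alpha\le2$ implies $\beta\ge\frac12$. The bound is therefore $\|f\|_k^2X^\epsilon\cdot X/H$, and $X/H=A/X$.
\end{proof}

\subsection{From Hyper-Kloosterman Sums to Poincar\'e Series}

\begin{lem}\label{lem:signed}
Assume $(M_\beta)$. Let $Q\ge1$ and $1\le X_1,X_2\ll X$, and let $Y\in C_c^k((\R^\times)^2\times\R^+)$. Then
\[ \sum_{q\ge1}\sum_D\frac{S_q(D)}{|D_1D_2|}\,Y\Bigl(\frac{D_1}{QX_1},\frac{D_2}{QX_2},\frac qQ\Bigr)\ll\|Y\|_k\,X^\epsilon\Bigl(\frac XQ+X^\beta\Bigr). \]
\end{lem}
\begin{proof}
Extend $Y$ by zero to $(\R^\times)^3$. Put $A=X_1X_2/Q$, and change variables to
\[ x_i=\frac{D_i}{qX_i},\qquad\tau=\frac{Aq^3}{D_1D_2}. \]
The weight becomes $Y(\tau x_1^2x_2,\,\tau x_1x_2^2,\,\tau x_1x_2)$, which is supported in a fixed compact subset of $(\R^\times)^3$. Divide it by $|\tau|$, expand in a Fourier series on a large box, and insert smooth cutoffs in each variable. This writes the weight as a sum over $n\in\Z^3$ of products
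\[ |\tau|\,f_1(x_1)\overline{f_2(x_2)}\,f_3(\tau),\qquad f_i\in C_c^\infty(\R^\times). \]
The coefficients are $O(\|Y\|_k(1+|n|)^{-k})$, and $\|f_i\|_j\ll_j(1+|n|)^j$. As $k$ is at our disposal, it is enough to treat one product, with a bound depending polynomially on finitely many derivatives of the $f_i$.

Define $V$ by $\hat V(t)=Af_3(At)$. Then $\hat V(0)=0$, so by Theorem~\ref{thm:identity} the sum over $q\ne0$ and $D$ attached to our product is exactly $\cQ((f_1)_{X_1},(f_2)_{X_2};V)$. Since $V(\nu)\ll\|f_3\|_2(1+|\nu|/A)^{-2}$, Cauchy's inequality bounds this by a constant times
\[ \|f_3\|_2\sum_{j\ge0}4^{-j}\,\cM\bigl((f_1)_{X_1};2^jA\bigr)^{1/2}\,\cM\bigl((f_2)_{X_2};2^jA\bigr)^{1/2}. \]
The lemma follows from $(M_\beta)$, because $A/X_1=X_2/Q$ and $A/X_2=X_1/Q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:MtoP}]
Let $F=\Phi*\Phi^*$, so that $\|F\|_k\ll\|\Phi\|_k^2$. By Proposition~\ref{prop:geometric} and \eqref{eq:Weil},
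\[ \|P_q(\Phi,C)\|^2=I_q(F,C)\ll\|F\|_0\,C^\epsilon(1+C/q^2). \]
This proves $(P_1)$.

Now assume $(M_\beta)$, and let $C=QX$ with $Q\le X\le Q^{1/\beta}\le Q^{5/3}$. Choose a non-negative $W\in C_c^\infty(\R^+)$ which is at least $1$ on $[1,2]$. Each $I_q(F,C)$ is non-negative, so the sum in $(P_{1/\beta})$ is at most
\[ \sum_qW\Bigl(\frac qQ\Bigr)\sum_D\frac{S_q(D)}{|D_1D_2|}\,\cO_F\Bigl(\frac DC\Bigr)+O(\|F\|_0Q^{1+\epsilon}). \]
The terms that occur have $q\le|D_i|\ll C$. A smooth dyadic partition of unity splits the sum into $O(\log^2 2X)$ pieces, with $|D_i|\asymp QX_i$ and $1\le X_i\ll X$.

Suppose first that $\min(X_1,X_2)\le(X/Q)^{1/2}$. By \eqref{eq:Weil}, the piece is
\[ \ll\|F\|_0\,Q^\epsilon(X_1X_2)^{1/2}\ll\|F\|_0\,Q^\epsilon X^{3/4}Q^{-1/4}\le\|F\|_0\,Q^{1+\epsilon}. \]

Otherwise $|D_i|/C\asymp X_i/X\ge(QX)^{-1/2}=y$ for both $i$. By the third part of Proposition~\ref{prop:geometric}, the piece has the form considered in Lemma~\ref{lem:signed}, with $\|Y\|_k\ll\|F\|_kQ^\epsilon$. It is therefore
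\[ \ll\|F\|_k\,Q^\epsilon(X/Q+X^\beta)\ll\|F\|_k\,Q^{1+\epsilon}.\qedhere \]
\end{proof}

\subsection{Sums of Kloosterman Sums}
Put $\alpha_0=1$ and
\[ \alpha_{j+1}=\frac{2-2\theta\alpha_j}{1+2\theta-2\theta\alpha_j}=\frac{14-5\alpha_j}{12-5\alpha_j}. \]
This map is increasing on $[1,2]$, and its fixed points are $\frac1{2\theta}=\frac75$ and $2$. So the sequence $1,\frac97,\frac{53}{39},\ldots$ increases to $\frac75$.

By Proposition~\ref{prop:PtoM}, $(P_{\alpha_j})$ implies $(M_{1/\alpha_{j+1}})$. Since $1/\alpha_{j+1}>\frac57>\frac35$, Proposition~\ref{prop:MtoP} then gives $(P_{\alpha_{j+1}})$. Starting from $(P_1)$, we conclude that
\begin{equation}\label{eq:limit}
(P_\alpha)\text{ holds for every }\alpha<\tfrac75,\qquad(M_\beta)\text{ holds for every }\beta>\tfrac57.
\end{equation}

For Theorem~\ref{thm:main}, apply $(M_{5/7+\epsilon})$ to the function $xf(x)$, keep only the squares \eqref{eq:EisKl}, and multiply by $X^2$.

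For Theorem~\ref{thm:long}, use \eqref{eq:Lbound} with $\alpha=\frac75-\epsilon$. This gives \eqref{eq:long1}, since
\[ Q\,(C/Q^{12/5})^{5/7}=(C/Q)^{5/7}. \]
The bound \eqref{eq:long2} is Lemma~\ref{lem:signed} with $X_1=X_2=C/Q$.

For Corollary~\ref{cor:main}, we may assume that $X$ is large. Replace the cutoff $c\le X$ by a smooth weight which equals $1$ on $[X^{1-2\delta},X]$ and is supported in $[\frac12X^{1-2\delta},X+X^{1-2\delta}]$. By \eqref{eq:Deligne}, this changes each sum by less than $\frac12X^{1-\delta}$. The weight is a sum of $O(\log X)$ functions $f(c/X')$ with $X'\le2X$ and $\|f\|_k\ll X^{2\delta k}$. By Theorem~\ref{thm:main}, applied with $\epsilon/4$, the number of exceptional $a$ is
\[ \ll X^{2\delta-2}\cdot X^{4\delta k+\epsilon/2}\cdot X(A+X^{12/7}). \]
It remains to take $\delta\le\epsilon/(8k+4)$.\qed

If $\theta=0$ is admissible, then one application of Proposition~\ref{prop:PtoM} already gives $(M_{1/2})$. This is the conditional statement made in the introduction.

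\subsection{Exceptional Eigenvalues}
We now prove Theorem~\ref{thm:density}. We may assume that $\sigma\le\theta$, and it suffices to count the representations with conductor $q\in[Q,2Q)$, for $Q$ large. Each of them has a spherical newvector $\varpi$ on $\Gamma_0(q)\backslash G$, which we normalize to have first Fourier coefficient $1$. The newvectors of a given level are orthogonal.

Let $W_\mu$ be the spherical Whittaker function, and identify a positive diagonal matrix $d$ with the pair $(y_1,y_2)$ of its simple roots. We take two facts from \cite{BBM}. First, by \cite[section 2]{BBM}, Rankin--Selberg theory gives $\|\varpi\|^2\ll_\Omega q^{2+\epsilon}$. Second, \cite[Lemma 2]{BBM} provides a smooth $\phi\ge0$, supported near $(1,1)$ and depending on $\Omega$, such that for small $y$,
\[ y^{-2}\Bigl|\iint\phi(y_1,y_2)\,W_\mu(yy_1,yy_2)\,\frac{dy_1\,dy_2}{(y_1y_2)^3}\Bigr|\gg_{\Omega,\sigma}y^{-2\sigma} \]
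for all the parameters $\mu$ being counted.

Let $C=Q^{12/5-\epsilon}$ and $y=C^{-1/2}$. Define a right $SO(3)$-invariant function in Iwasawa coordinates by
\[ \Phi(ud)=\eta(u)\,\psi(b_yub_y^{-1})\,\phi(d). \]
Its derivatives are bounded independently of $Q$, and the second fact says that $|\ell_y(R(\Phi)\varpi)|\gg C^\sigma$. Bessel's inequality and \eqref{eq:limit} give
\[ \sum_{Q\le q<2Q}\sum_\varpi\frac{C^{2\sigma}}{Q^{2+\epsilon}}\ll\sum_{Q\le q<2Q}\|P_q(\Phi,C)\|^2\ll Q^{1+\epsilon}, \]
and the theorem follows.\qed

\section{Bounds for the Orbital Integrals}\label{sec:bounds}
It remains to prove the last two parts of Proposition~\ref{prop:geometric}. The statement about the support holds because $t=\Delta(u\,w(t)\,u')$.

By \eqref{eq:coset}, $\cO_F(t)$ is bounded by a constant times $\|F\|_0|t_1t_2|$ times the measure of the set of $u'$ for which $w(t)u'$ has bounded Pl\"ucker coordinates. On this set,
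\[ u'_{12},\ u'_{13}\ll|t_1|^{-1},\qquad u'_{23},\ u'_{12}u'_{23}-u'_{13}\ll|t_2|^{-1}. \]
Let $t_-$ and $t_+$ be the smaller and the larger of $|t_1|$ and $|t_2|$. For given $u'_{12}$ and $u'_{23}$, the entry $u'_{13}$ lies in an interval of length $O(1/t_+)$. We also have $u'_{12}u'_{23}\ll1/t_-$, so the pair $(u'_{12},u'_{23})$ lies in a region of area $\ll t_-^{-1}\log(2+|t_1t_2|^{-1})$. This proves the second part.

For the derivatives, let $d=\operatorname{diag}(d_1,d_2,d_3)\in G$ be positive. Then $d\,w(t)=w(t')$ with $t'=(d_3t_1,d_2d_3t_2)$. The substitution $u\mapsto dud^{-1}$ shows that $\cO_F(t')$ is a fixed character of $d$ times
\[ |t_1t_2|\iint F(d\,u\,w(t)\,u')\,e\Bigl(-y\Bigl(\frac{d_1}{d_2}u_{12}+\frac{d_2}{d_3}u_{23}+u'_{12}+u'_{23}\Bigr)\Bigr)\,du\,du'. \]
The operators $t_i\partial_{t_i}$ correspond to derivatives in $\log d$ at $d=I$. Each such derivative falls on the character, falls on $F$, or brings down a linear combination of $yu_{12}$ and $yu_{23}$. By \eqref{eq:bruhat}, we have $u_{12}\ll|t_2|^{-1}$ and $u_{23}\ll|t_1|^{-1}$ on the support of the integrand. So these factors are bounded when $|t_1|,|t_2|\gg y$, and the same estimate of the measure proves the third part.\qed

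\end{document}
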